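\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\l}{\lambda}
\begin{document}
\title[A loop group method for superdiffusion]{A loop group method for superdiffusion in an integrable spin chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
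\subjclass[2020]{Primary 82C23, 37K10, Secondary 22E67, 58E20, 60B20.}
\keywords{Loop group; extended frame; Landau-Lifshitz circuit; superdiffusion; Kardar-Parisi-Zhang exponent}
\pagestyle{plain}

\begin{abstract}
We prove that the integrated spin current of the isotropic Landau-Lifshitz
circuit at infinite temperature is of exact order $t^{1/3}$. This establishes
the conjectured Kardar-Parisi-Zhang exponent $3/2$ for this model.
\end{abstract}
\maketitle

\section*{Introduction}
Integrable spin chains with rotational symmetry are believed to transport spin
superdiffusively. In equilibrium at zero magnetization, a disturbance should
spread over a distance $t^{2/3}$ in time $t$, and the net spin crossing a given
bond should be of order $t^{1/3}$. Thus the dynamical exponent should be $3/2$,
as for the Kardar-Parisi-Zhang (KPZ) equation, although the dynamics contains no
noise.

This behaviour was found numerically for the quantum Heisenberg chain by
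Ljubotina, \v{Z}nidari\v{c} and Prosen \cite{LZP}, and for the classical lattice
Landau-Lifshitz chain in \cite{PZ, DKSD}. It has been observed in experiments
\cite{Wei}. Krajnik and Prosen \cite{KP} introduced a minimal model for it, a
deterministic circuit of unit vectors in $\R^3$, which we call the
\textit{Landau-Lifshitz circuit}. They found the same exponent there by
simulation; see also \cite{KIP}.

Generalized hydrodynamics explains the exponent by slowly moving solitons of
large size \cite{GV, DGIV}, and it predicts that the diffusion constant is
infinite \cite{IDMP}. These arguments are not rigorous; a survey is \cite{BGI}.
For stochastic particle systems the order $t^{1/3}$ of the current has been
proved, for instance by Bal\'azs and Sepp\"al\"ainen \cite{BS} for the
asymmetric exclusion process. Their method rests on monotone couplings, which are
not available for spins. For deterministic dynamics, Aggarwal \cite{Aggarwal} has
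justified the ballistic motion of quasiparticles in the Toda lattice. We know of
no earlier proof of the exponent $3/2$, as an upper or as a lower bound, for any
isotropic integrable chain.

In this paper we prove both bounds for the Landau-Lifshitz circuit. If the
initial spins are independent and uniformly distributed, then the spin $J_t$
which has crossed a bond up to time $t$ satisfies
\[
 c\,t^{1/3}\le \left(\E|J_t|^p\right)^{1/p}\le C\,t^{1/3}
\]
for every $p\ge1$ and all large $t$ (Theorem \ref{thm:main}).

Our approach comes from harmonic maps. The circuit is a discretization of the
equation for harmonic maps of the Minkowski plane into $\mathrm{SU}_2$, which
can be solved by factorizing loops \cite{Uhlenbeck, DPW, TU}. Dorfmeister,
Inoguchi and Kobayashi \cite{DIK} showed that the loop group method needs no
bi-invariant metric. It applies equally to solvable and nilpotent targets, where
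the problem becomes linear on abelian quotients. For
random solutions, we follow the extended frame in two targets of this kind.

At a non-real value of the loop parameter $\l$, the frame is a map into
hyperbolic $3$-space, which we regard as a solvable group as in \cite{DIK}. Its
abelian component has independent increments in spacelike directions. At
$\l=\infty$, the jets of the frame take values in nilpotent groups, and their
first abelian quotient is the current. The upper bound is obtained by passing
from the first target to the second through a sequence of scales of $|\l|$.
The main new step is that subharmonicity in $\l$ forces the fluctuations to decay
faster than $|\l|^{-3/2}$, apart from the noise created at each scale. The lower
bound is an induction over the nilpotent groups.

Several ingredients are borrowed. The factorization of quaternionic polynomials
is classical \cite{GM}. The invariance of product measures under the elementary
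move is in \cite{KP}; it is the analogue of Burke's property, and it was used for
discrete wave maps by Brze\'zniak and Jendrej \cite{BJ}. The use of
subharmonicity for matrix products goes back to Herman \cite{Herman}, and our
iteration follows the compactness method of Avellaneda and Lin \cite{AL}.

Section \ref{sc:Pre} collects facts on matrices and subharmonic functions. In
Section \ref{sc:model} we define the circuit, state the main theorem and give the
zero-curvature representation. Random loops are factorized in Section
\ref{sc:loops}, and the main estimate for extended frames is proved in Section
\ref{sc:estimate}. The main theorem is deduced in Section \ref{sc:proof}. In
Section \ref{sc:applications} we apply it to the correlation function and to
scaling limits, and we say what remains open.

\section{Preliminaries}\label{sc:Pre}
\subsection{Basic facts}
We identify the quaternions with the real span of $\mathrm{SU}_2$ in the complex
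$2\times2$ matrices, and $\R^3$ with the imaginary quaternions. Let $\C_+$ be the
upper half plane. For $z\in\C_+$ set
\[
 \Sigma_z=\{\Re z+(\Im z)S \;|\; S\in\R^3,\ |S|=1\}.
\]
This sphere consists of normal matrices with eigenvalues $z$ and $\bar z$.
It carries the uniform probability measure.

Let $\|\cdot\|$ be the operator norm. For an invertible matrix $A$ put
\[
 \ell(A)=\log\|A\|-\tfrac12\log|\det A|\ \ge 0.
\]
Then $2\ell(A^{-1}B)$ is the distance between the images of $A$ and $B$ in the
hyperbolic space $\mathbb H^3=\mathrm{GL}_2\C/\C^*\mathrm U_2$. Hence
$\ell(A^{-1})=\ell(A)$ and $\ell(AB)\le\ell(A)+\ell(B)$. Gromov's four point
condition in $\mathbb H^3$ \cite[III.H.1]{BH} gives an absolute constant $\kappa$
such that
\begin{equation}\label{eq:fourpoint}
 \ell(A^{-1}B)+\ell(P)\le
 \max\left\{\ell(A)+\ell(B^{-1}P),\ \ell(B)+\ell(A^{-1}P)\right\}+\kappa
\end{equation}
for all invertible $A$, $B$, $P$.

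For a random variable $X$ we write $\|X\|_p=(\E|X|^p)^{1/p}$. The notation
$X=\cO(b)$ means that $\|X\|_p\le C_p\,b$ for every $p\ge1$. Constants may depend
on the parameter $\tau$ of the model, but never on the number of spins, on $\l$
or on the scales.

\begin{Lemma}\label{lem:defect}
Let $A$ and $B$ be independent non-zero random matrices, and assume that the law
of $B$ is invariant under conjugation by $\mathrm{SU}_2$. Then
\[
 0\le\log\|A\|+\log\|B\|-\log\|AB\|=\cO(1).
\]
\end{Lemma}
\begin{proof}
We may replace $B$ by $kBk^{-1}$, where $k\in\mathrm{SU}_2$ is uniform and
independent. Choose unit vectors $u$, $v$ with $|Au|=\|A\|$ and $|B^*v|=\|B\|$.
Then $\|AkBk^{-1}\|\ge\|A\|\,\|B\|\,|\langle u,kv\rangle|$, and
$|\langle u,kv\rangle|^2$ is uniform on $[0,1]$.
\end{proof}

\subsection{Subharmonic functions}
Let $\D$ be the unit disk with coordinate $\zeta=\xi+i\eta$, and let
$\D_+=\D\cap\C_+$. We denote by $\cS$ the set of continuous non-negative
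subharmonic functions on $\D_+$ which extend continuously by zero to the interval
$(-1,1)$. Such a function, extended by zero, is subharmonic on $\D$. By the mean
value inequality it is bounded on $|\zeta|\le 3/4$ by a multiple of its integral.
Comparison with the harmonic measure of the arc of radius $3/4$ then gives an
absolute constant $C_0$ with
\begin{equation}\label{eq:linear}
 G(\zeta)\le C_0\,\eta\int_{\D_+}G
 \qquad (G\in\cS,\ \zeta\in\D_+,\ |\zeta|\le 1/2).
\end{equation}

We use two more standard facts. A sequence of non-negative subharmonic functions
which is bounded in $L^1$ has a subsequence converging in $L^1_{\rm loc}$ to a
subharmonic function \cite[Theorem 4.1.9]{Hormander}. A non-negative subharmonic
function is locally bounded and, by Caccioppoli's inequality, belongs to
$W^{1,2}_{\rm loc}$.

\begin{Lemma}\label{lem:positivepart}
Let $u\in W^{1,2}_{\rm loc}$ be real valued. If $|u|$ is weakly subharmonic, then
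so is $u_+=\max(u,0)$.
\end{Lemma}
\begin{proof}
Let $\phi\ge0$ be a test function and put $m_\epsilon=\min(u_+/\epsilon,1)$.
Testing $|u|$ with $\phi\, m_\epsilon$ we obtain
\[
 0\ge\int m_\epsilon\nabla u_+\cdot\nabla\phi
 +\frac1\epsilon\int_{\{0<u<\epsilon\}}\phi\,|\nabla u|^2
 \ge\int m_\epsilon\nabla u_+\cdot\nabla\phi .
\]
Now let $\epsilon\to0$.
\end{proof}

\section{The Landau-Lifshitz circuit}\label{sc:model}
\subsection{The model}
Fix a real number $\tau\ne0$. For unit vectors $S_1,S_2\in\R^3$ put
$\sigma^2=\frac12(1+S_1\cdot S_2)$ and
\begin{equation}\label{eq:gate}
 S_1'=\frac{\sigma^2S_1+\tau^2S_2+\tau S_1\times S_2}{\sigma^2+\tau^2},\qquad
 S_2'=S_1+S_2-S_1'.
\end{equation}
These are again unit vectors, as we shall see in Lemma \ref{lem:flip}.

\begin{Definition}[\cite{KP}]
Let $S_x(0)$, $x\in\Z$, be independent uniformly distributed unit vectors.
\begin{enumerate}
\item The \textit{Landau-Lifshitz circuit} at infinite temperature is the field
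$S_x(t)$, $t=0,1,2,\dots$, in which time $t+1$ is obtained from time $t$ by
applying \eqref{eq:gate} to every pair $(S_x(t),S_{x+1}(t))$ with
$x\equiv t \bmod 2$.
\item The \textit{integrated current} is the net spin which has passed from the
site $-1$ to the site $0$:
\[
 J_t=\sum_{0\le s<t,\ s\ {\rm odd}}\left(S_0(s+1)-S_0(s)\right).
\]
\end{enumerate}
\end{Definition}

Our main result is the following.
\begin{Theorem}\label{thm:main}
For every $\tau\ne0$ and $p\ge1$ there are positive constants $c$, $C$ and $t_0$
such that
\[
 c\,t^{1/3}\le\|J_t\|_p\le C\,t^{1/3}\qquad\mbox{for all } t\ge t_0 .
\]
\end{Theorem}

\begin{Remark}
For small $\tau$ the circuit is a time discretization of the lattice
Landau-Lifshitz chain \cite{KP}. For large $\tau$ the two spins are exchanged up
to a term $\pm\tau^{-1}S_1\times S_2$. The formal limit is then the system
$U_v=V\times U$, $V_u=U\times V$, which is the harmonic map equation from the
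Minkowski plane into $\mathrm{SU}_2$ in null coordinates \cite{TU}.
\end{Remark}

\subsection{Zero-curvature representation}
In what follows $\l$ is a complex scalar, and so it commutes with quaternions.

\begin{Lemma}\label{lem:flip}
Let $z\ne w$ be points of $\C_+$, and let $p\in\Sigma_z$, $q\in\Sigma_w$. Put
$r=p^*-q$, $p'=r^{-1}pr$ and $q'=r^{-1}qr$. Then the following hold{\rm:}
\begin{enumerate}
\item $(\l-p)(\l-q)=(\l-q')(\l-p')$.
\item The map $(p,q)\mapsto(p',q')$ preserves the product measure on
$\Sigma_z\times\Sigma_w$.
\item If $p=\tau+S_1$ and $q=-\tau+S_2$, then $q'=-\tau+S_1'$ and $p'=\tau+S_2'$,
with $S_1'$, $S_2'$ as in \eqref{eq:gate}.
\end{enumerate}
\end{Lemma}
\begin{proof}
We have $r\ne0$ because $p^*\in\Sigma_z$. Let $M\in\R^3$ be the imaginary part of
$p+q$, so that $r=\Re z-\Re w-M$.

(1): Since $r$ commutes with $p+q$, we have $p'+q'=p+q$. Moreover
$qp\,r=|p|^2q-qpq=r\,pq$, that is, $q'p'=pq$.

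(2): The map rotates $p$ and $q$ about $M$ through an angle which depends only on
$M$. The conditional law of $(p,q)$ given $M$ is invariant under such rotations.

(3): Here $r=2\tau-M$ and $|M|^2=4\sigma^2$. From $MS_2=S_1M$ we get
$-MS_2M=4\sigma^2S_1$. Hence
$r^*S_2r=4\tau^2S_2+4\tau S_1\times S_2+4\sigma^2S_1$, and
$|r|^2=4(\tau^2+\sigma^2)$.
\end{proof}

By (2) the spins at every fixed time are independent and uniform. The law of the
field is therefore invariant under the shifts $(t,x)\mapsto(t,x+2)$ and
$(t,x)\mapsto(t+1,x+1)$.

For $q\in\Sigma_z$ and $|\l|>|z|$ define
\begin{equation}\label{eq:Lax}
 L(q;\l)=\frac{\l-q}{\sqrt{(\l-z)(\l-\bar z)}}\in\mathrm{SL}_2\C ,
\end{equation}
with the branch for which $L(q;\infty)=\id$. This is holomorphic in $\l$, and it
is a unit quaternion for real $\l$. So $L(q;\bar\l)^*L(q;\l)=\id$.

Put $z_\pm=\pm\tau+i$. Set $q_x(t)=\tau+S_x(t)\in\Sigma_{z_+}$ if $x\equiv t$,
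and $q_x(t)=-\tau+S_x(t)\in\Sigma_{z_-}$ otherwise. By Lemma \ref{lem:flip} the
following definition is consistent.

\begin{Definition}
The \textit{extended frame} $\Phi(t,x)=\Phi(t,x;\l)$, $|\l|>|z_+|$, is given by
$\Phi(0,0)=\id$ and
\[
 \Phi(t,x+1)=\Phi(t,x)L(q_x(t);\l),\qquad
 \Phi(t+1,x)=\Phi(t,x)\ \ \mbox{if } x\equiv t \bmod 2 .
\]
\end{Definition}

The $m$-jet of $\Phi$ at $\l=\infty$ takes values in a nilpotent Lie group. For
$m=1$ this group is $\R^3$, and we write
\begin{equation}\label{eq:Sym}
 \Phi(t,x;\l)=\id-\l^{-1}\psi(t,x)+O(\l^{-2}).
\end{equation}
Then $\psi(t,x+1)-\psi(t,x)=S_x(t)$, and $J_t=-\psi(t,0)$. Note that
$J_{2n+1}=J_{2n}$, so that it suffices to consider even times.

\section{Decompositions of random loops}\label{sc:loops}
\subsection{Divisors}
It will be essential to allow parameters other than $z_\pm$. A
\textit{multi-index} is a finitely supported function $\alpha:\C_+\to\Z$. We
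write $e_\pm$ for the indicator functions of $z_\pm$.

\begin{Definition}
Let $z_1,\dots,z_N\in\C_+$, and let $q_j\in\Sigma_{z_j}$ be independent and
uniform. We call
\[
 P(\l)=(\l-q_1)\cdots(\l-q_N)
\]
a \textit{random loop}. Its \textit{type} is the multi-index $\omega$ which counts
the $z_j$ with multiplicity. A multi-index $\alpha$ is \textit{admissible} if
$0\le\alpha\le\omega$.
\end{Definition}

\begin{Proposition}\label{prop:divisors}
Let $P$ be a random loop. Almost surely, for every ordering of its parameters
there is exactly one factorization of $P$ into linear factors with the parameters
in that order. For each fixed ordering these factors are independent and uniform.
\end{Proposition}
\begin{proof}
Any two orderings are connected by exchanges of distinct neighbours. So existence
and the last assertion follow from Lemma \ref{lem:flip}.

Let $z$ be one of the parameters. The matrix $z-q_j$ is invertible if $z_j\ne z$.
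Otherwise it has rank one, and its image is a uniformly distributed line. By
induction on the number of factors, $P(z)\ne0$ almost surely.

Suppose now that $P=P_1(\l-q)$ with $q\in\Sigma_z$. Let $a\l+b$ be the remainder
of $P$ modulo the real polynomial $(\l-z)(\l-\bar z)=(\l-q^*)(\l-q)$. It is
non-zero since $P(z)\ne0$, and it is divisible on the right by $\l-q$. Hence
$a\ne0$ and $q=-a^{-1}b$. Thus the last factor is determined by its parameter.
As $P_1$ does not vanish at any of the parameters either, we can repeat the
argument.
\end{proof}

For admissible $\alpha$, choose an ordering which lists the parameters counted by
$\alpha$ first, and let $P_\alpha$ be the product of the corresponding factors.
Exchanges within the two blocks do not change this product, so the
\textit{divisor} $P_\alpha$ is well defined. If $\alpha\le\beta$, then
$P_\alpha^{-1}P_\beta$ is a random loop of type $\beta-\alpha$. It is independent
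of $P_\alpha$, and its divisors are the loops $P_\alpha^{-1}P_{\alpha+\mu}$.

We write $\hat P_\alpha$ for the corresponding product of the normalized factors
\eqref{eq:Lax}. Take for $P$ the product of the $\l-q_x(0)$ with $-2N\le x<2N$.
Each application of \eqref{eq:gate} exchanges two neighbouring factors. Counting
these exchanges we find, for even $t$, $x$ and large $N$,
\begin{equation}\label{eq:framedivisor}
 \Phi(t,x)=\Phi(0,-2N)\,\hat P_\alpha,\qquad
 \alpha=\left(N+\tfrac{x-t}2\right)e_++\left(N+\tfrac{x+t}2\right)e_- .
\end{equation}

\subsection{Maps into hyperbolic space}
Let $\l\in\C_+$ be different from all parameters. Then
$\alpha\mapsto P_\alpha(\l)$ defines a map into $\mathbb H^3$. We shall see that
it is governed by the scalar function
\[
 h_\alpha(\l)=\ell(P_\alpha(\l)).
\]
Put
\[
 a_z(\l)=\log\left|\frac{\l-\bar z}{\l-z}\right|,\qquad
 \gamma_z=\tfrac12\left(a_z\coth a_z-1\right),
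\]
so that $0\le\gamma_z\le a_z/2$. For a multi-index $\mu$ put
\[
 \gamma_\mu=\sum_z\mu(z)\gamma_z,\qquad v_\mu=\sum_z|\mu(z)|\,a_z^2 .
\]

\begin{Proposition}\label{prop:height}
Let $\alpha$ and $\beta$ be admissible. Then at every such $\l$ the following
hold{\rm:}
\begin{enumerate}
\item If $\alpha\le\beta$, then
$\ell(P_\alpha^{-1}P_\beta)=h_\beta-h_\alpha+\cO(1)$.
\item $h_\beta-h_\alpha=\gamma_{\beta-\alpha}
+\cO\big(1+v_{\beta-\alpha}^{1/2}\big)$.
\item $0\le\ell(P_\alpha^{-1}P_\beta)-|h_\beta-h_\alpha|=\cO(1)$.
\end{enumerate}
\end{Proposition}
\begin{proof}
(1): Apply Lemma \ref{lem:defect} to $P_\alpha$ and $P_\alpha^{-1}P_\beta$.

(2): By passing through $\min(\alpha,\beta)$ we may assume $\alpha\le\beta$. Write
$P_\alpha^{-1}P_\beta$, up to a scalar, as a product $B_1\cdots B_m$ of
independent linear factors with $|\det B_j|=1$. Fix a unit row vector $e$. By
Lemma \ref{lem:defect}, applied with a rank one projection as $A$,
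\[
 \ell(P_\alpha^{-1}P_\beta)=\log|eB_1\cdots B_m|+\cO(1)=\sum_{j=1}^m X_j+\cO(1),
\]
where $X_j=\log|eB_1\cdots B_j|-\log|eB_1\cdots B_{j-1}|$.

Let $z$ be the parameter of $B_j$ and $a=a_z(\l)$. The matrix $B_j$ is normal, its
singular values are $e^{\pm a/2}$, and its eigenlines are uniformly distributed.
Hence, conditionally on the preceding factors, $X_j$ has the law of
\[
 \tfrac12\log\left(e^{a}U+e^{-a}(1-U)\right),\qquad U \mbox{ uniform on } [0,1].
\]
So the $X_j$ are independent and $|X_j|\le a/2$. Integration gives
$\E X_j=\gamma_z(\l)$. The claim follows from Hoeffding's inequality and (1).

(3): The first inequality is the triangle inequality. By (1), with $\omega$ the
type of $P$,
\[
 \ell(P_\alpha^{-1}P)=h_\omega-h_\alpha+\cO(1),\qquad
 \ell(P_\beta^{-1}P)=h_\omega-h_\beta+\cO(1).
\]
Insert this into \eqref{eq:fourpoint} with $A=P_\alpha$ and $B=P_\beta$.
\end{proof}

\begin{Remark}
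The space $\mathbb H^3$ is a solvable Lie group, namely $G(1,1)$ in the notation
of \cite{DIK}. The function $\log|eA|$ on $\mathrm{SL}_2\C$ used in (2) is, up to
a factor, the projection onto its abelian quotient. Statement (3) says that this
one coordinate determines all distances up to a bounded error, also in timelike
directions, where no independence is available.
\end{Remark}

\subsection{A Green function}
Let $u$ be the hyperbolic cosine of the distance from $\l$ to $z$ in the
Poincar\'e metric of $\C_+$. Then $u=\coth a_z$, and so
\[
 2\gamma_z=\frac u2\log\frac{u+1}{u-1}-1=\frac1{3u^2}+\frac1{5u^4}+\cdots .
\]
This is the Legendre function $Q_1(u)$. Near $z$ we have
$\gamma_z\sim-\frac12\log|\l-z|$. Legendre's equation therefore gives
\begin{equation}\label{eq:Green}
 \left(\Delta-2(\Im\l)^{-2}\right)\gamma_z=-\pi\delta_z .
\end{equation}

Write $\gamma_\pm=\gamma_{z_\pm}$ and $g=\gamma_--\gamma_+$. For $\l=-1/\zeta$ and
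$z=z_\pm$ we have $1/u=2\eta/(1\pm2\tau\xi+|z_+|^2|\zeta|^2)$. Hence $\gamma_\pm$
is real analytic near $\zeta=0$, and
\begin{equation}\label{eq:expansion}
 \gamma_\pm=\tfrac23\eta^2\left(1\mp4\tau\xi+O(|\zeta|^2)\right),\qquad
 g=\tfrac{16}3\tau\xi\eta^2+O(|\zeta|^4).
\end{equation}
The orders $2$ and $3$ of these two functions are the source of the exponent
$3/2$.

For a function $\phi$ on $\{\l\in\C_+\;|\;|\l|>R\}$ and for $n\ge1$ put
\[
 [\phi]_R=\int_{\D_+}|\phi(-R/\zeta)|\,d\xi\, d\eta,\qquad
 A(R)=1+(n/R^3)^{1/2}.
\]
Below $R_0\ge8|z_+|$ is a large constant which depends only on $\tau$. The next
lemma shows that, seen from $|\l|>R$, the mean effect of $n$ time steps is that of
about $n/R^3$ factors with parameters of size $R$.

\begin{Lemma}\label{lem:sweep}
For $n\ge1$ and $R\ge R_0$ there is a multi-index $\nu$, supported in
$|z|\le R/2$, such that
\[
 \sum_z|\nu(z)|\le Cn/R^3,\qquad [\,ng-\gamma_\nu\,]_R\le CA(R).
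\]
\end{Lemma}
\begin{proof}
Let $\chi(\l)=\chi_1(|\l|/R)$, where $\chi_1$ is a fixed smooth function which
vanishes on $[0,1/4]$ and equals $1$ on $[1/2,\infty)$. On $\C_+$ put
\[
 m=-\pi^{-1}\left(2\nabla\chi\cdot\nabla g+g\Delta\chi\right).
\]
By \eqref{eq:expansion} we have $|g|\le C|\l|^{-3}$ and $|\nabla g|\le C|\l|^{-4}$
for large $|\l|$. So $|m|\le CR^{-5}$ and $\int|m|\le CR^{-3}$.

By \eqref{eq:Green}, the difference $\chi g-\int\gamma_z\,m(z)\,d^2z$ is
annihilated by $\Delta-2(\Im\l)^{-2}$. It tends to zero at $\R\cup\{\infty\}$,
because $0\le\gamma_z\le a_z/2$ and $m$ is bounded with bounded support. By the
maximum principle it vanishes. Thus
\[
 g(\l)=\int\gamma_z(\l)\,m(z)\,d^2z\qquad(|\l|>R).
\]

Let $N$ be the integer part of $n\int|m|$. Sample $N$ points independently with
density proportional to $|m|$, and give each the sign of $m$. This defines a
random multi-index $\nu$. For $|z|\le R/2$ and $|\l|>R$ we have
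$a_z(\l)\le\log3$. Hence $\gamma_\nu(\l)$ has mean $ng(\l)+O(1)$ and variance at
most $CN$. So the expectation of $[ng-\gamma_\nu]_R$ is at most $C(1+\sqrt N)$,
and some realization of $\nu$ has the required property.
\end{proof}

\section{Estimates for extended frames}\label{sc:estimate}
\subsection{A decay lemma}
By \eqref{eq:linear}, functions in $\cS$ decay linearly at the origin. We need a
rate better than $3/2$. It holds for $|f|$ if $|f\pm b\eta^2|$ are also close to
$\cS$.

\begin{Lemma}\label{lem:decay}
There are absolute constants $K\ge4$, $b>0$ and $\delta>0$ with the following
property. Let $f\in L^1(\D_+)$ be real valued and let $G_{-1},G_0,G_1\in\cS$.
Assume that
\[
 \int_{\D_+}|f|\le1,\qquad
 \sum_{j=-1}^1\int_{\D_+}\Big|G_j-|f+jb\eta^2|\Big|\le\delta .
\]
Then
\begin{equation}\label{eq:decay}
 K^2\int_{\D_+\cap\{|\zeta|<1/K\}}|f|\le\theta:=\tfrac12K^{-3/2}.
\end{equation}
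\end{Lemma}
\begin{proof}
Put $b=K^{1/4}$, where $K$ will be chosen at the end. Suppose that
\eqref{eq:decay} fails for sequences $f^i$, $G^i_j$ with $\delta^i\to0$. After
passing to a subsequence, the extensions of $G_j^i$ by zero converge in
$L^1_{\rm loc}(\D)$ and almost everywhere to subharmonic functions $G_j$. We may
also assume that $|f^i+jb\eta^2|\to G_j$ almost everywhere on $\D_+$. Since
$4b\eta^2f^i=|f^i+b\eta^2|^2-|f^i-b\eta^2|^2$, the functions $f^i$ converge almost
everywhere to
\[
 f=\frac{G_1^2-G_{-1}^2}{4b\eta^2}\in W^{1,2}_{\rm loc}(\D_+),
\]
and $G_j=|f+jb\eta^2|$. By \eqref{eq:linear} we have $|f|\le C_0\eta$ for
$|\zeta|<1/2$.

Apply Lemma \ref{lem:positivepart} to $f-b\eta^2$ and to $-f-b\eta^2$. It shows
that
\[
 W=(f-b\eta^2)_++(-f-b\eta^2)_+=(|f|-b\eta^2)_+
\]
is weakly subharmonic on $\D_+$. Take its subharmonic representative. For
$|\zeta|<1/2$ it satisfies $0\le W\le C_0\eta$, so its extension by zero is
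subharmonic on this disk. There it vanishes outside the strip
$0\le\eta\le C_0/b$.

This strip covers at most the fraction $C/b$ of any disk of radius $1/28$. Seven
applications of the mean value inequality give $W\le C_1b^{-7}$ on $|\zeta|<1/4$,
with an absolute constant $C_1$. Hence
\[
 |f|\le bK^{-2}+C_1b^{-7}=(1+C_1)K^{-7/4}\qquad(|\zeta|<1/K).
\]
The left hand side of \eqref{eq:decay} for $f^i$ converges to that for $f$,
because $|f^i|-G_0^i\to0$ in $L^1(\D_+)$ and $G_0^i\to G_0$ in
$L^1_{\rm loc}(\D)$. The limit is at most $\frac\pi2(1+C_1)K^{-7/4}$. For a large
absolute constant $K$ this is less than $\theta$, a contradiction.
\end{proof}

\subsection{Iteration over scales}
Let $P$ be a random loop of type $ne_++ne_-$, and put
\[
 T=\hat P_{ne_+}^{-1}\hat P_{ne_-},\qquad
 D=\ell(P_{ne_-})-\ell(P_{ne_+}),\qquad f=D-ng .
\]
By \eqref{eq:framedivisor}, $T$ has the law of $\Phi(2n,0)$. Since
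$a_{z_\pm}(\l)\le C/|\l|$ for $|\l|\ge R_0$, Proposition \ref{prop:height} gives
\begin{equation}\label{eq:trivial}
 f(\l)=\cO\left(1+\sqrt n/|\l|\right),\qquad
 0\le\ell(T(\l))-|D(\l)|=\cO(1).
\end{equation}
This alone would only yield $J_{2n}=\cO(\sqrt n)$. The following theorem improves
the power of $|\l|$.

\begin{Theorem}\label{thm:frames}
For all $n\ge1$ and $R\ge R_0$ we have
\[
 [f]_R=\cO\left(1+(n/R^3)^{1/2}\right),\qquad
 [\ell(T)]_R=\cO\left(1+n/R^3\right).
\]
\end{Theorem}
\begin{proof}
The second estimate follows from the first, \eqref{eq:trivial} and
$|g|\le C|\l|^{-3}$. Here and below, pointwise bounds of the form $\cO(\cdot)$ are
integrated over $\D_+$ by Minkowski's inequality. Let $K$, $b$, $\delta$, $\theta$
be as in Lemma \ref{lem:decay}. Fix $R\ge R_0$ and $s\ge1$, and write $A=A(R)$.

{\bfseries Step 1.} We construct three subharmonic functions. Take $\nu$ from
Lemma \ref{lem:sweep}, and let $k$ be the least integer with
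$k\ge\frac32bsR^2$. Choose a random loop $Q$, with all parameters in
$|z|\le R/2$, and a multi-index $c$ such that $c$, $c+ne_++ne_-$ and
\[
 \alpha=c+ne_+,\qquad \beta=c+ne_-,\qquad
 \beta_j=\beta-\nu+jke_+\quad(j=0,\pm1)
\]
are all admissible for $Q$. This only requires $c$ and the type of $Q$ to be
large. We realize $P$ as $Q_c^{-1}Q_{c+ne_++ne_-}$, which has the correct law. Put
\[
 G_j=\ell\big(Q_\alpha^{-1}Q_{\beta_j}\big)
 =\log\big\|\hat Q_\alpha^{-1}\hat Q_{\beta_j}\big\| .
\]
The matrix on the right is holomorphic for $|\l|>R/2$, including $\l=\infty$, and
it is unitary for real $\l$. Hence $G_j(-R/\zeta)$ belongs to $\cS$.

Let $h$ now refer to $Q$. For $|\l|>R$ we have $v_{\beta_j-\beta}\le C(A^2+s)$. So
the three parts of Proposition \ref{prop:height} give
\begin{align*}
 D&=h_\beta-h_\alpha+\cO(1),\\
 h_{\beta_j}-h_\beta&=-\gamma_\nu+jk\gamma_++\cO(A+\sqrt s),\\
 G_j&=|h_{\beta_j}-h_\alpha|+\cO(1).
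\end{align*}
Consequently $G_j=|f+jk\gamma_++(ng-\gamma_\nu)|+\cO(A+\sqrt s)$. By Lemma
\ref{lem:sweep},
\begin{equation}\label{eq:error}
 E_s:=\sum_{j=-1}^1\Big[\,G_j-|f+jk\gamma_+|\,\Big]_R=\cO(A+\sqrt s).
\end{equation}

{\bfseries Step 2.} We pass from $R$ to $KR$. By \eqref{eq:expansion},
\[
 \left|s^{-1}k\,\gamma_+(-R/\zeta)-b\eta^2\right|\le C/R\qquad(\zeta\in\D_+).
\]
We fix $R_0$ so large that $\pi C/R_0\le\delta/2$. If $[f]_R\le s$ and
$E_s\le\delta s/2$, then Lemma \ref{lem:decay} applies to $f/s$ and $G_j/s$, as
functions of $\zeta=-R/\l$. Its conclusion reads $[f]_{KR}\le\theta s$. By
\eqref{eq:error} and Markov's inequality we obtain, for every $q\ge1$,
\begin{equation}\label{eq:tail}
 \Prob\big([f]_{KR}>\theta s\big)\le\Prob\big([f]_R>s\big)
 +C_q\left((A/s)^q+s^{-q/2}\right).
\end{equation}
This inequality involves only the law of $P$. So it does not matter that the
auxiliary loop $Q$ depends on $s$ and $R$.

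Take $q=2p+2$ and integrate \eqref{eq:tail} against $ps^{p-1}ds$ over $s\ge A$.
For $s<A$ we bound the left hand side by $1$. This gives
$\E[f]_{KR}^p\le\theta^p\,\E[f]_R^p+C_pA^p$, and hence
\begin{equation}\label{eq:recursion}
 \big\|[f]_{KR}\big\|_p\le\theta\,\big\|[f]_R\big\|_p+C_p\,A(R).
\end{equation}

{\bfseries Step 3.} We iterate. Put $R_i=K^iR_0$ and
$\phi_i=\|[f]_{R_i}\|_p/A(R_i)$. Since $A(R)\le K^{3/2}A(KR)$ and
$\theta K^{3/2}=1/2$, the inequality \eqref{eq:recursion} implies
$\phi_{i+1}\le\frac12\phi_i+C_p$. By \eqref{eq:trivial}, $\phi_0\le C_p$. So the
$\phi_i$ are bounded independently of $i$ and $n$. For $R_i\le R<R_{i+1}$ we have
$[f]_R\le K^2[f]_{R_i}$ and $A(R_i)\le K^{3/2}A(R)$. This completes the proof.
\end{proof}

\section{The order of the current}\label{sc:proof}
In this section we prove Theorem \ref{thm:main}. We may assume $t=2n$, and we
identify $T$ with $\Phi(2n,0)$.

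\subsection{The upper bound}
Put $R=\max(R_0,n^{1/3})$ and $G(\zeta)=\ell(T(-R/\zeta))$, so that $G\in\cS$. By
\eqref{eq:Sym},
\[
 T(-R/\zeta)=\id-\zeta J_{2n}/R+O(\zeta^2).
\]
The matrix $iJ_{2n}$ is Hermitian with eigenvalues $\pm|J_{2n}|$. Hence
$G(i\eta)=\eta|J_{2n}|/R+O(\eta^2)$. Letting $\eta\to0$ in \eqref{eq:linear} and
using Theorem \ref{thm:frames}, we obtain
\[
 |J_{2n}|\le C_0R\,[\ell(T)]_R=\cO(n^{1/3}).
\]

\subsection{The lower bound}
Put $R=n^{1/3}$. If the lower bound fails for some $p\ge1$, then $J_{2n}/R\to0$ in
probability along a sequence $n\to\infty$. We show that this is impossible.

{\bfseries Step 1.} We pass to a limit. For $x\ge0$ let $y=2\lfloor xR^2\rfloor$.
Consider the following functions of $\zeta=-R/\l$:
\begin{gather*}
 U_n(x)=\Phi(0,y)^{-1}\Phi(2n,y),\\
 X_n^0(x)=\Phi(0,0)^{-1}\Phi(0,y),\qquad X_n^1(x)=\Phi(2n,0)^{-1}\Phi(2n,y).
\end{gather*}
They are holomorphic on disks which exhaust $\C$. Each $U_n(x)$ has the law of
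$T$, and
\begin{equation}\label{eq:rectangle}
 U_n(x)=X^0_n(x)^{-1}U_n(0)X_n^1(x).
\end{equation}

The logarithms of their norms are subharmonic in $\zeta$ and invariant under
$\zeta\mapsto\bar\zeta$. Fix $r$ and $x$. The integrals of these logarithms over
$|\zeta|<2r$ are bounded in every $L^p$ as $n\to\infty$. For $U_n$ this is Theorem
\ref{thm:frames} at the radius $R/2r$. For $X_n^i$ it follows from Proposition
\ref{prop:height} (1), (2) and \eqref{eq:expansion}. By the mean value inequality,
their suprema over $|\zeta|\le r$ are bounded in every $L^p$ as well.

By Montel's and Prokhorov's theorems we may therefore assume that
$(U_n(j),X_n^0(j),X_n^1(j))_{j=0,1,2,\dots}$ converges in law, locally uniformly
in $\zeta$. The limit $(U(j),X^0(j),X^1(j))_j$ consists of random entire functions
with values in $\mathrm{SL}_2\C$. They equal $\id$ at $\zeta=0$, and they are unit
quaternions for real $\zeta$. All $U(j)$ have the same law.

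By \eqref{eq:trivial} we have $\E\,\ell(T(\l))\ge n|g(\l)|-C$ for $|\l|\ge R$.
More generally, Proposition \ref{prop:height} (2) is an estimate for a sum of
centred variables plus an error $\cO(1)$. Its proof thus gives $|\E D-ng|\le C$
at every $\l$, and so the same inequality holds for all $|\l|\ge R_0$. By
\eqref{eq:expansion} and uniform integrability,
\begin{equation}\label{eq:nontrivial}
 \E\,\ell\big(U(0)(\zeta)\big)\ge\tfrac{16}3|\tau\xi|\,\eta^2-C
 \qquad(\zeta\in\C_+).
\end{equation}
In particular $U(0)$ is not almost surely the constant $\id$.

{\bfseries Step 2.} We show that $X^0=X^1$. Write
$X_n^i(x)=\id+\zeta W_n^i(x)+O(\zeta^2)$. Each $W_n^i$ is a rescaled sum of
independent uniform unit vectors, so it converges in law to a Brownian motion in
$\R^3$. Moreover $W_n^0(x)-W_n^1(x)$ is the difference of two variables with the
law of $J_{2n}/R$. By our assumption it tends to zero in probability. Hence
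$(W_n^0,W_n^1)$ converges to $(W,W)$ for a single Brownian motion $W$. We include
this pair in the joint convergence of Step 1.

Fix a real $\zeta$. The process $X_n^i$ solves $dX=X_-\,dZ^i_n$, where the jumps
of $Z_n^i$ are the independent matrices $L(q_{2l})L(q_{2l+1})-\id$. Here
$L(\pm\tau+S)=\cos\vartheta_\pm+S\sin\vartheta_\pm$ with
$\vartheta_\pm=\zeta/R+O(R^{-2})$. Therefore
\[
 Z^i_n(x)=\zeta W_n^i(x)-\zeta^2x+o(1),
\]
locally uniformly in probability. On bounded intervals the martingale part of
$Z^i_n$ has bounded quadratic variation, and its mean has bounded total variation.

Under these conditions the solutions of the linear equations converge, jointly
with the driving processes, to the solution of the limiting It\^o equation
\cite[Theorem 5.4]{KurtzProtter}. So $X^0(j)(\zeta)$ and $X^1(j)(\zeta)$ both
equal the value at $j$ of the unique strong solution of
\[
 dX=X(\zeta\,dW-\zeta^2dx),\qquad X(0)=\id .
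\]
This holds almost surely for all rational $\zeta$, and hence $X^0=X^1=:X$. Now
\eqref{eq:rectangle} becomes
\begin{equation}\label{eq:conjugate}
 U(j)=X(j)^{-1}U(0)X(j),\qquad X(j)=\id+\zeta W(j)+O(\zeta^2).
\end{equation}

{\bfseries Step 3.} We go through the nilpotent groups of jets. Suppose that for
some $m\ge1$ we have, almost surely and for all $j$,
\[
 U(j)=\id+\zeta^mB_j+\zeta^{m+1}B_j'+O(\zeta^{m+2}).
\]
This is true for $m=1$. The coefficient $B_j$ is a quaternion of trace zero, so
$B_j\in\R^3$. From \eqref{eq:conjugate} we obtain
\[
 B_j=B_0,\qquad B'_j=B_0'+2B_0\times W(j).
\]
All $B_j'$ have the same law. Hence the variables $B_0\times W(j)$ form a tight
family.

Put $N_j=j^{-1/2}W(j)$ and $N_j'=j^{-1/2}(W(2j)-W(j))$. Then $B_0\times N_j$ and
$B_0\times N_j'$ tend to zero in probability, and so does $|B_0|Y_j$, where
\[
 Y_j=\min_{|e|=1}\left(|e\times N_j|+|e\times N_j'|\right).
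\]
The law of $Y_j$ does not depend on $j$. It is concentrated on $(0,\infty)$,
because $N_j$ and $N_j'$ are independent non-degenerate Gaussian vectors. It
follows that $B_0=0$ almost surely, and our hypothesis holds for $m+1$.

By induction $U(0)=\id$ almost surely. This contradicts \eqref{eq:nontrivial}, and
Theorem \ref{thm:main} is proved. \qed

\section{Applications}\label{sc:applications}
\subsection{The correlation function}
For even $t$ put $M_k(t)=S_{2k}(t)+S_{2k+1}(t)$ and
\[
 c_t(k)=\E\left(M_k(t)\cdot M_0(0)\right).
\]
The dynamical exponent is usually defined by the width of this function.

\begin{Corollary}
We have $\sum_kc_t(k)=2$, and there are positive constants $c$, $C$ such that
\[
 c\,t^{2/3}\le\sum_k|k|\,c_t(k)\le C\,t^{2/3}
\]
for all large even $t$.
\end{Corollary}
\begin{proof}
Let $t=2n$ and $V(k)=\E|\psi(t,2k)-\psi(0,0)|^2$. By translation invariance,
\[
 V(k+1)-2V(k)+V(k-1)=2c_t(k).
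\]
If $|k|\ge n$, then the multi-indices of $(0,0)$ and $(t,2k)$ in
\eqref{eq:framedivisor} are comparable. By Proposition \ref{prop:divisors} the
increment of $\psi$ is then a sum of $2|k|$ independent uniform unit vectors, so
$V(k)=2|k|$. Hence $c_t$ has finite support and total mass $2$.

The function $V(k)-\sum_j|k-j|c_t(j)$ is affine in $k$. It equals
$\pm\sum_jj\,c_t(j)$ for $\pm k$ large, and so it vanishes. At $k=0$ this gives
$\sum_j|j|c_t(j)=\E|J_t|^2$. Now apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Scaling limits}
Extend $\psi$ to $[0,\infty)\times\R$ by bilinear interpolation, and put
\[
 \psi_\epsilon(t,x)=\epsilon\,\psi(\epsilon^{-3}t,\epsilon^{-2}x).
\]
This is the $1:2:3$ scaling of the KPZ class.

\begin{Corollary}
As $\epsilon\to0$, the fields $\psi_\epsilon$ are tight for locally uniform
convergence. Every limit $\Psi$ has Brownian increments in $x$ at each fixed time,
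and it satisfies
\[
 c\,|t-s|^{2/3}\le\E|\Psi(t,x)-\Psi(s,x)|^2\le C\,|t-s|^{2/3}
\]
for all $s$, $t$ and $x$.
\end{Corollary}
\begin{proof}
The increments of $\psi$ along the edges of the lattice are bounded. By
stationarity, Theorem \ref{thm:main} and the independence of the spins at a fixed
time,
\[
 \psi_\epsilon(t,x)-\psi_\epsilon(s,y)=\cO\left(|t-s|^{1/3}+|x-y|^{1/2}\right)
\]
uniformly in $\epsilon$. Kolmogorov's criterion gives tightness. The remaining
assertions follow from Donsker's theorem, Theorem \ref{thm:main} and uniform
integrability.
\end{proof}

\begin{Remark}
We have determined the exponent, but not the limit. The uniqueness of $\Psi$
remains open, and so does the conjecture \cite{KP} that $c_t$ is asymptotically
given by the stationary KPZ scaling function. Our constants depend on $\tau$, so
the chain in continuous time is not covered, and we make no claim about the
quantum chain.
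\end{Remark}

\begin{thebibliography}{99}
\bibitem{Aggarwal} A.~Aggarwal, Effective velocities in the Toda lattice,
preprint (2025).

\bibitem{AL} M.~Avellaneda and F.-H.~Lin, Compactness methods in the theory of
homogenization, \textit{Comm. Pure Appl. Math.} \textbf{40} (1987), 803--847.

\bibitem{BS} M.~Bal\'azs and T.~Sepp\"al\"ainen, Order of current variance and
diffusivity in the asymmetric simple exclusion process, \textit{Ann. of Math.}
\textbf{171} (2010), 1237--1265.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \textit{Metric Spaces of
Non-Positive Curvature}, Springer, 1999.

\bibitem{BJ} Z.~Brze\'zniak and J.~Jendrej, Statistical mechanics of the wave
maps equation in dimension $1+1$, arXiv:2206.13605.

\bibitem{BGI} V.~B.~Bulchandani, S.~Gopalakrishnan and E.~Ilievski,
Superdiffusion in spin chains, \textit{J. Stat. Mech.} (2021), 084001.

\bibitem{DKSD} A.~Das, M.~Kulkarni, H.~Spohn and A.~Dhar, Kardar-Parisi-Zhang
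scaling for an integrable lattice Landau-Lifshitz spin chain,
\textit{Phys. Rev. E} \textbf{100} (2019), 042116.

\bibitem{DGIV} J.~De Nardis, S.~Gopalakrishnan, E.~Ilievski and R.~Vasseur,
Superdiffusion from emergent classical solitons in quantum spin chains,
\textit{Phys. Rev. Lett.} \textbf{125} (2020), 070601.

\bibitem{DIK} J.~F.~Dorfmeister, J.~Inoguchi and S.-P.~Kobayashi, A loop group
method for affine harmonic maps into Lie groups, \textit{Adv. Math.} \textbf{298}
(2016), 207--253.

\bibitem{DPW} J.~Dorfmeister, F.~Pedit and H.~Wu, Weierstrass type representation
of harmonic maps into symmetric spaces, \textit{Comm. Anal. Geom.} \textbf{6}
(1998), 633--668.

\bibitem{GV} S.~Gopalakrishnan and R.~Vasseur, Kinetic theory of spin diffusion
and superdiffusion in XXZ spin chains, \textit{Phys. Rev. Lett.} \textbf{122}
(2019), 127202.

\bibitem{GM} B.~Gordon and T.~S.~Motzkin, On the zeros of polynomials over
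division rings, \textit{Trans. Amer. Math. Soc.} \textbf{116} (1965), 218--226.

\bibitem{Herman} M.~R.~Herman, Une m\'ethode pour minorer les exposants de
Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme
d'Arnold et de Moser sur le tore de dimension 2, \textit{Comment. Math. Helv.}
\textbf{58} (1983), 453--502.

\bibitem{Hormander} L.~H\"ormander, \textit{The Analysis of Linear Partial
Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{IDMP} E.~Ilievski, J.~De Nardis, M.~Medenjak and T.~Prosen,
Superdiffusion in one-dimensional quantum lattice models,
\textit{Phys. Rev. Lett.} \textbf{121} (2018), 230602.

\bibitem{KIP} \v{Z}.~Krajnik, E.~Ilievski and T.~Prosen, Absence of normal
fluctuations in an integrable magnet, \textit{Phys. Rev. Lett.} \textbf{128}
(2022), 090604.

\bibitem{KP} \v{Z}.~Krajnik and T.~Prosen, Kardar-Parisi-Zhang physics in
integrable rotationally symmetric dynamics on discrete space-time lattice,
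\textit{J. Stat. Phys.} \textbf{179} (2020), 110--130.

\bibitem{KurtzProtter} T.~G.~Kurtz and P.~Protter, Weak limit theorems for
stochastic integrals and stochastic differential equations, \textit{Ann. Probab.}
\textbf{19} (1991), 1035--1070.

\bibitem{LZP} M.~Ljubotina, M.~\v{Z}nidari\v{c} and T.~Prosen,
Kardar-Parisi-Zhang physics in the quantum Heisenberg magnet,
\textit{Phys. Rev. Lett.} \textbf{122} (2019), 210602.

\bibitem{PZ} T.~Prosen and B.~\v{Z}unkovi\v{c}, Macroscopic diffusive transport in
a microscopically integrable Hamiltonian system, \textit{Phys. Rev. Lett.}
\textbf{111} (2013), 040602.

\bibitem{TU} C.-L.~Terng and K.~Uhlenbeck, $1+1$ wave maps into symmetric spaces,
\textit{Comm. Anal. Geom.} \textbf{12} (2004), 345--388.

\bibitem{Uhlenbeck} K.~Uhlenbeck, Harmonic maps into Lie groups (classical
solutions of the chiral model), \textit{J. Differential Geom.} \textbf{30} (1989),
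1--50.

\bibitem{Wei} D.~Wei et al., Quantum gas microscopy of Kardar-Parisi-Zhang
superdiffusion, \textit{Science} \textbf{376} (2022), 716--720.
\end{thebibliography}
\end{document}
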